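\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{xcolor,tcolorbox,enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,citecolor=green!50!black,linkcolor=red!60!black]{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\Scan}{\textup{\textsc{Scan}}}
\newcommand{\Explore}{\textup{\textsc{Explore}}}
\newcommand{\true}{\textup{TRUE}}
\newcommand{\false}{\textup{FALSE}}

\newtheorem{result}{Result}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
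\newtcolorbox{graybox}{colback=black!10,boxrule=0pt,arc=0pt}

\title{Christofides' Bound for Graphic TSP in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well the cost of {\em graphic TSP} can be estimated from a sublinear number of distance queries. We show that for every fixed $\epsilon>0$, a $(3/2+\epsilon)$-approximation can be computed in $\Ot(n)$ time. The best previous ratios were $11/6$ in $\Ot(n)$ time and $5/3$ in $n^{2-\Omega(1)}$ time, both due to Behnezhad, Roghani, Rubinstein, and Saberi [ICALP'24].

\medskip
Our running time is optimal up to polylogarithmic factors. Our ratio meets the barrier identified by the same authors: any constant improvement would beat the greedy algorithm for estimating bipartite matchings in near-linear time.

\medskip
Earlier estimators turn a large matching or path cover directly into a short tour. We use a greedy 2-matching for a different purpose. It makes the parity correction in Christofides' algorithm free on almost all of a vertex cover of the graph. What remains is sparse, and is captured by a linear program that can be solved locally. The same idea gives a deterministic single-pass streaming algorithm that outputs a $(3/2+\epsilon)$-approximate tour in $O(n/\epsilon^2)$ words of space.
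\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents
\clearpage

\section{Introduction}

The {\em traveling salesman problem} (TSP) asks for the shortest closed walk through $n$ given points. A {\em sublinear time} algorithm may ask for the distance between any two points. It has to estimate the optimal cost in much less than the $\Theta(n^2)$ time needed to read all distances.

For general metrics, the spanning tree estimator of Czumaj and Sohler \cite{CS09} gives a $(2+\epsilon)$-approximation in $\Ot(n)$ time. Azarmehr and Behnezhad \cite{AB26} recently obtained a $(2-\delta)$-approximation in $n^{2-\Omega(1)}$ time, for an absolute constant $\delta>0$. In polynomial time, the ratio $3/2$ of Christofides and Serdyukov \cite{Chr76,Ser78} has been known for decades. We show that for graphic metrics this classical guarantee is available, up to $\epsilon$, in near-linear time.

\paragraph{Graphic TSP:} Here the distances are those of an unknown connected unweighted graph $G$, and we write $\tau(G)$ for the optimal cost. Chen, Kannan, and Khanna \cite{CKK20} gave the first sublinear estimators with ratio below $2$. Together with the matching estimator of Behnezhad \cite{Beh21}, their work gives ratio about $27/14$ in $\Ot(n)$ time. Behnezhad, Roghani, Rubinstein, and Saberi \cite{BRRS24} used path covers to reach $11/6+\epsilon$ in $\Ot(n)$ time, and they reached $5/3+\epsilon$ in $n^{2-\Omega_\epsilon(1)}$ time.

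They also showed that a ratio below $3/2$ in $n^{1+o(1)}$ time would give an algorithm, with the same running time, that distinguishes bipartite graphs with a perfect matching from those in which only slightly more than half of the vertices can be matched. They attained $3/2+\epsilon$ for $(1,2)$-TSP. For graphic TSP the range between $3/2$ and $11/6$ stayed open. Our main result closes it.

\begin{graybox}
\begin{result}[Formally as Theorem~\ref{thm:main}]\label{res:main}
For any fixed $\epsilon>0$, there is a randomized algorithm that runs in $\Ot(n)$ time and w.h.p.\ returns an estimate $\widetilde\tau$ with
\[
\tau(G)\;\le\;\widetilde\tau\;\le\; n+\tfrac12\tau(G)+\epsilon n .
\]
In particular, it $(3/2+\epsilon)$-approximates the cost of graphic TSP.
\end{result}
\end{graybox}

The bound $n+\tau(G)/2$ is the guarantee of Christofides' algorithm when it is given the whole graph. Result~\ref{res:main} improves the near-linear estimator of \cite{BRRS24}, and it improves their subquadratic estimator in both ratio and time. It also covers $(1,2)$-TSP, which becomes graphic after adding one vertex adjacent to all others. See Table~\ref{tbl}.

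\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|}
\hline
Running Time & Approximation Ratio & Reference\\
\hline\hline
$\Ot(n)$ & $27/14+\epsilon\approx1.929$ & \cite{CKK20,Beh21}\\\hline
$\Ot(n)$ & $11/6+\epsilon\approx1.834$ & \cite{BRRS24}\\\hline
$n^{2-\Omega_\epsilon(1)}$ & $5/3+\epsilon\approx1.667$ & \cite{BRRS24}\\\hline
$\Ot(n)$ & $3/2+\epsilon$ & \textbf{This work} (Result~\ref{res:main})\\
\hline\hline
$n^{1+\Omega(1)}$ (conditional) & $3/2-\epsilon$ & \cite{BRRS24}\\\hline
$\Omega(n^2)$ & $1+\epsilon_0$ & \cite{CKK20}\\\hline
\end{tabular}
\caption{Algorithms (top) and lower bounds (bottom) for estimating graphic TSP.}
\label{tbl}
\end{table}

\paragraph{Streaming:} Our main structural lemma also applies when the edges of $G$ arrive in a stream. To our knowledge, the best ratio previously obtained in one pass and $\Ot(n)$ space is about $11/6$, for estimating the cost \cite{CKK20,CKT23}.

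\begin{graybox}
\begin{result}[Formally as Theorem~\ref{thm:stream}]\label{res:stream}
For any $\epsilon>0$, there is a deterministic single-pass algorithm that uses $O(n/\epsilon^2)$ words and outputs a $(3/2+\epsilon)$-approximate graphic TSP tour.
\end{result}
\end{graybox}

In contrast, for weighted graphs any constant ratio below $2$ needs $\Omega(n^2)$ space in one pass \cite{CKT23}.

\paragraph{What is not proved here:} The optimality of the ratio $3/2$ is conditional, as it is in \cite{BRRS24}; see Section~\ref{sec:lb}. We make no claim about general metrics. The constant hidden in the running time of Result~\ref{res:main} is doubly exponential in a polynomial of $1/\epsilon$, whereas the near-linear algorithms of \cite{BRRS24} depend polynomially on $1/\epsilon$.

\paragraph{Further related work:} In polynomial time, ratios below $3/2$ are known for graphic TSP; see e.g.\ \cite{MS16,SV14}. Chen, Khanna, and Tan \cite{CKT23} beat ratio $2$ with $\Ot(n^{3/2})$ queries for metrics that have a spanning tree of unit edges. Alipour and Nowzari \cite{AN26} estimate $(1,2)$-TSP within $1.414$ in $n^{2-\Omega(1)}$ time. Alipour \cite{Ali26} studies the Held--Karp bound in the semi-streaming model.

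\section{Technical Overview}\label{sec:overview}

Doubling a spanning tree gives a tour of cost less than $2n$, so it is natural to measure a tour by its {\em savings} over $2n$. Result~\ref{res:main} says that we can certify half of the optimal savings. Two tools each lose exactly this factor. The first is the greedy matching, which is our only way to handle dense parts of $G$ in near-linear time. The second is Christofides' algorithm, which we want to apply to sparse parts. Running one after the other would certify only a quarter of the savings. The main point of the paper is that the two can be combined so that the factor is lost once.

\paragraph{Free parity correction:} Christofides' algorithm takes a spanning tree and pays for a set of edges that fixes the odd degrees. Choose a small set $H$ of {\em hubs} that dominates all vertices of large degree, and attach these vertices directly to their hubs in the tree. Suppose that $z$ is adjacent to a vertex $u$ that is attached to a hub $h$. Replacing the tree edge $uh$ by $uz$ costs nothing. It leaves the degree of $u$ unchanged, and it flips the parities of $z$ and $h$. So if $z$ has a {\em private} neighbor $u$ of this kind, then for the purpose of parity correction $z$ can be merged into $h$.

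A 2-matching supplies private neighbors. Orient its paths, and give each vertex of degree two its successor. If the 2-matching is maximal, the set $Z$ of these vertices covers the edges of $G$. We run a random greedy 2-matching on a small random fraction of the edges. Then almost all matched vertices have large degree, few cycles form, and $G-Z$ has bounded average degree. We still pay at most $\tau(G)/2$ for parity correction, but now only the vertices outside $Z$ impose constraints. Changing the tree during parity correction is in the spirit of M\"omke and Svensson \cite{MS16}. Large linear forests were used to build tours in high-degree regular graphs by Feige, Ravi, and Singh \cite{FRS14}.

\paragraph{A local linear program:} Following Wolsey \cite{Wol80}, parity correction costs at most half the weight of any fractional edge vector that puts weight $2$ on every cut. The constraints of small sets are local. The other constraints cannot simply be dropped, since a long path and a long cycle look the same locally. We show that they matter only in {\em thin} regions, where balls grow linearly. There we replace them by two kinds of constraints. A cut that lies in a single ball needs weight $2$, and we find such cuts with the distance oracle by extending the bridge test of \cite{BRRS24}. For a cut that is spread over distant balls, we ask for weight $1$ in each ball separately. To prove that this suffices, we view an optimal packing of odd cuts as a tree and examine its long paths. Azarmehr and Behnezhad \cite{AB26} use a related decomposition of a dual tree into branching regions and intervals, for a different purpose.

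\paragraph{Running time:} The linear program has bounded degree, so its value can be estimated by exploring constant-radius neighborhoods of a few vertices, in the manner of \cite{PR07,KMW06}. One difficulty remains. A vertex outside $Z$ may have $\Omega(n)$ neighbors, and we must test each of them for membership in $Z$. A single test costs $\Ot(n)$ on average \cite{Beh21}. We show that all of these tests together still cost $\Ot(n)$ on average. The reason is that a vertex with many neighbors outside $Z$ is matched early, and early matches are cheap to verify.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Problem Definition:} Let $G=(V,E)$ be a connected simple graph on $n\ge3$ vertices with shortest path metric $d$. A query returns $d(u,v)$ in unit time. A {\em tour} is a multiset of edges that connects $V$ and has even degree at every vertex. The graphic TSP cost $\tau(G)$ is the minimum size of a tour, and $n\le\tau(G)\le 2n-2$. ``W.h.p.'' means with probability at least $1-n^{-c}$ for any desired constant $c$. The notation $\Ot(\cdot)$ hides polylogarithmic factors and factors that depend only on $\epsilon$.

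\paragraph{Graph Theory Definitions/Tools:} Let $B(v,r)$ be the set of vertices within distance $r$ of $v$, and let $\delta(S)$ be the set of edges with exactly one endpoint in $S$. An edge is {\em inside} a set if both of its endpoints are in the set. We write $x(F)=\sum_{e\in F}x_e$. For a vertex set $T$ of even size, a {\em $T$-join} is an edge set whose odd-degree vertices are exactly $T$. We use the half-integral form of the Edmonds--Johnson theorem, due to Lov\'asz. Laminarity follows by standard uncrossing.

\begin{proposition}[\cite{EJ73,Lov75}; see {\cite[Chapter 29]{Sch03}}]\label{prop:packing}
Let $j$ be the minimum size of a $T$-join in a connected multigraph. There is a laminar multiset $\mathcal L$ of $2j$ vertex sets, each containing an odd number of vertices of $T$, such that every edge lies in $\delta(S)$ for at most two members $S\in\mathcal L$.
\end{proposition}

\begin{observation}\label{obs:dom}
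For $D\ge1$, every $n$-vertex graph has a nonempty set of at most $2n/\sqrt D+1$ vertices that contains each vertex of degree at least $D$ or one of its neighbors.
\end{observation}
\begin{proof}
Pick each vertex with probability $1/\sqrt D$. Add the vertices of degree at least $D$ that have no picked neighbor, and one arbitrary vertex. The expected size is at most $n/\sqrt D+ne^{-\sqrt D}+1$.
\end{proof}

\paragraph{Random Greedy Matching:} Give the edges of a graph distinct ranks $\pi(e)$. The greedy matching considers the edges in order of rank, and takes an edge whenever both its endpoints are free. The following procedure decides whether a vertex $a$ is matched by an edge of rank below $r$.

\begin{algorithm}[H]
\caption{$\Scan(a,r)$.}\label{alg:scan}
\lIf{$\Scan(a,r)$ was already computed within this top-level call}{\Return that answer}
\For{each edge $ab$ with $\pi(ab)<r$, in increasing order of rank}{
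\lIf{$\Scan(b,\pi(ab))=\false$}{\Return \true}}
\Return \false
\end{algorithm}

It is correct by induction on $r$, because the matching edge of $a$ is its first edge $ab$ such that $b$ is still free at rank $\pi(ab)$. We say that the recursive call $\Scan(b,\pi(ab))$ is made {\em along} $ab$. The top-level call $\Scan(a,\infty)$ is the vertex oracle of \cite{Beh21}, and the recursive calls are the negations of the edge oracle there. We use the following bound, which builds on \cite{YYI09}.

\begin{proposition}[{\cite[Lemma 3.8]{Beh21}}]\label{prop:beh}
Fix an $N$-vertex graph and an edge $e$, and order the edges uniformly at random. Run $\Scan(a,\infty)$ separately for every vertex $a$. The expected total number of calls along $e$, including those answered from memory, is $O(\log N)$.
\end{proposition}

\section{A New Meta Algorithm for Graphic TSP}\label{sec:meta}

This section shows how a 2-matching reduces the cost of parity correction. Nothing here is specific to the sublinear model.

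A {\em 2-matching} $Q$ is a multiset of edges of $G$ in which every vertex has degree at most two. Its nontrivial components are paths and cycles, where two parallel edges count as a cycle. Let $V(Q)$ be the set of vertices of positive degree in $Q$, and let $Z$ be the set of vertices of degree two.

\begin{definition}[Anchoring]
A nonempty set $H\subseteq V$ {\em anchors} $Q$ if it meets every cycle of $Q$, and every vertex of $V(Q)$ is in $H$ or has a neighbor in $H$. We call the vertices of $H$ {\em hubs}.
\end{definition}

\begin{algorithm}[H]
\caption{A tour from a 2-matching $Q$ and a set $H$ that anchors it.}\label{alg:meta}
For each $v\notin H$, choose a neighbor $p(v)$ that is closer to $H$. Let $F=\{v\,p(v):v\notin H\}$.

For each $v$ within distance one of $H$, let $h(v)=v$ if $v\in H$, and $h(v)=p(v)$ otherwise.

Orient each component of $Q$ as a directed path or cycle. Let $s(z)$ be the successor of $z\in Z$.

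Form the multigraph $G^*$ from $G$ by merging each $z\in Z\setminus H$ into the hub $h(s(z))$.

Let $T$ be the set of nodes of $G^*$ at which $F$ has odd degree. Find a minimum $T$-join $J$ of $G^*$, and view it as a set of edges of $G$.

\For{each $z\in Z\setminus H$ that has odd degree in the multiset $F+J$}{
Let $u=s(z)$. If $u\in H$, add the edge $uz$. Otherwise replace the edge $u\,p(u)$ of $F$ by $uz$.}

While the result is disconnected, add two copies of an edge of $G$ between two components.
\end{algorithm}

\begin{lemma}\label{lem:swap}
Algorithm~\ref{alg:meta} produces a tour of size at most $n+|J|+2|H|$.
\end{lemma}
\begin{proof}
{\em Parity.} By the choice of $J$, every node of $G^*$ contains an even number of vertices that have odd degree in $F+J$. A vertex outside $H\cup Z$ is a node by itself, so its degree is even. The iteration for $z$ changes the parities of $z$ and $h(s(z))$ and of no other vertex. These two vertices lie in the same node. Since $s$ is injective, no edge of $F$ is replaced twice. After the loop, all vertices outside $H$ have even degree, and each node still contains an even number of odd vertices. No node contains two hubs, so the hubs have even degree too.

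{\em Connectivity.} After the loop, each $v\notin H$ is joined to a {\em parent}. The parent is the predecessor of $v$ in $Q$ if the edge $v\,p(v)$ was replaced, and is $p(v)$ otherwise. We claim that following parents always leads to a hub. While we are outside $V(Q)\cup H$, the distance to $H$ decreases. From a vertex of $V(Q)\setminus H$ we move either to a hub or one step backwards along $Q$. We cannot move backwards forever, because every cycle of $Q$ meets $H$. So there are at most $|H|$ components, and the last line adds fewer than $2|H|$ edges.

{\em Size.} We have $|F|=n-|H|$. The loop adds an edge only when $s(z)\in H$, which happens at most $|H|$ times. The total is at most $(n-|H|)+|J|+|H|+2|H|$.
\end{proof}

\section{A Local Linear Program for Parity Correction}\label{sec:lp}

We now bound $|J|$ by a linear program whose constraints have bounded size. In Sections~\ref{sec:lp}--\ref{sec:estimator} we assume that $1/\epsilon$ is an integer and that $n$ is large in terms of $\epsilon$. We set
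\[
k=\frac{10}{\epsilon},\qquad W=\frac{64k}{\epsilon},\qquad R=\frac{20W}{\epsilon},\qquad \eta=\frac{\epsilon}{32W}.
\]

\begin{definition}[Thin Vertex]
Fix a set $U\subseteq V$. A vertex $v$ is {\em thin} if $B(v,4W)\subseteq U$ and $|B(v,4W)|\le kW$.
\end{definition}

Let $\LP(U)$ be the minimum of $x(E)$ over all $x\in\mathbb R_{\ge0}^E$ that satisfy the following constraints.
\begin{enumerate}[label=(C\arabic*)]
\item For every nonempty $S\subseteq U$ with $|S|\le R$ and $G[S]$ connected, $x(\delta(S))\ge2$.
\item For every thin $v$ and every $S\subseteq B(v,W)$ that contains $v$ but not all of its neighbors, the edges of $\delta(S)$ inside $B(v,W)$ have total weight at least $1$.
\item For every thin $v$ and every $\emptyset\ne S\subsetneq V$ such that all edges of $\delta(S)$ are inside $B(v,3W)$, $x(\delta(S))\ge2$.
\end{enumerate}

\begin{theorem}\label{thm:structure}
For every $U\subseteq V$ we have $\LP(U)\le\tau(G)+\epsilon n$. Suppose moreover that $H$ anchors a 2-matching $Q$, that $|H|\le\eta n$, and that $V\setminus U\subseteq Z\cup H$. Then
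\[
\tau(G)\le n+\tfrac12\LP(U)+3\epsilon n.
\]
\end{theorem}

The theorem follows from two lemmas.

\begin{lemma}\label{lem:lpupper}
For every $U\subseteq V$, $\LP(U)\le\tau(G)+64kn/W$.
\end{lemma}

\begin{lemma}\label{lem:join}
If $H$ anchors $Q$ and $V\setminus U\subseteq Z\cup H$, then the join $J$ of Algorithm~\ref{alg:meta} satisfies
\[
|J|\le\tfrac12\LP(U)+10W\Big(\frac{2n}{R}+3|H|\Big)+\frac{10n}{k}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
The first claim is Lemma~\ref{lem:lpupper}. By Lemmas~\ref{lem:swap} and~\ref{lem:join},
\[
\tau(G)\le n+\tfrac12\LP(U)+(30W+2)|H|+\frac{20Wn}{R}+\frac{10n}{k}.
\]
Each of the last three terms is at most $\epsilon n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lpupper}]
Let $\Omega$ be an optimal tour. It crosses every cut at least twice, so its multiplicity vector satisfies (C1) and (C3). To satisfy (C2), repeat the following step as long as possible. If some thin $v$ has a neighbor $w$ such that $\Omega$ contains no $v$--$w$ path inside $B(v,W)$, add $vw$ to $\Omega$ and call $v$ the {\em owner} of this edge. At the end (C2) holds. It remains to count the added edges.

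Take a maximal set $C$ of owners at pairwise distance more than $W/8$. The balls $B(c,W/16)$ for $c\in C$ are disjoint. Each has at least $W/16$ vertices because $G$ is connected. So $|C|\le16n/W$.

Fix $c\in C$. Since $c$ is thin, there is an integer $\rho\in(W/4,W/2]$ such that at most $4k$ vertices are at distance exactly $\rho$ from $c$. Let $X=B(c,\rho)$, and note that $X\ne V$ because $n>kW$. Since $\Omega$ connects $V$, every component of $\Omega[X]$ has an edge leaving $X$, and so contains a vertex at distance exactly $\rho$ from $c$. Hence $\Omega[X]$ starts with at most $4k$ components.

Consider an added edge $vw$ whose owner $v$ is within distance $W/8$ of $c$. This edge is inside $X$, and $X\subseteq B(v,W)$. So when it is added, it merges two components of $\Omega[X]$. There are therefore at most $4k$ such edges. Every owner is within distance $W/8$ of $C$, so at most $4k|C|\le64kn/W$ edges are added in total.
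\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:join}]
Apply Proposition~\ref{prop:packing} to $G^*$ and $T$. Represent the laminar multiset by a tree $\mathcal T$ with one edge for each of its $2|J|$ members, together with a map $\phi$ from $V$ to the nodes of $\mathcal T$. Deleting an edge $f$ of $\mathcal T$ splits $V$, through $\phi$, into two nonempty {\em sides}, namely the corresponding member and its complement. Let $\delta(f)\subseteq E$ be the cut between them. The map $\phi$ has two properties:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item Adjacent vertices of $G$ are mapped to nodes at distance at most $2$.
\item Every vertex of $V\setminus U$ is mapped to the same node as some hub.
\end{enumerate}
Property (ii) holds because $V\setminus U\subseteq Z\cup H$, and each vertex of $Z\setminus H$ was merged into a hub.

Let $x$ be an optimal solution of $\LP(U)$. Call $f$ {\em good} if $x(\delta(f))\ge2$, and {\em bad} otherwise. By (i), $\sum_f x(\delta(f))\le2x(E)$, so at most $\LP(U)$ edges are good. Put $\mu=2n/R+3|H|$. It suffices to prove that at most $20W\mu+20n/k$ edges are bad.

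\medskip\noindent{\em Step 1: Edges with a small side.} Call a set {\em small} if it has at most $R$ vertices and contains no hub. Suppose that a side $S$ of $f$ is small. Then $S\subseteq U$ by (ii). Any component $S'$ of $G[S]$ has $\delta(S')\subseteq\delta(f)$, so $f$ is good by (C1).

Call the other edges of $\mathcal T$ {\em central}, and assume there is at least one. If $f$ lies on the path between two central edges, then each side of $f$ contains a side of one of them, so $f$ is central. Thus the central edges form a subtree $\mathcal C$. Let $\psi(v)$ be the node of $\mathcal C$ nearest to $\phi(v)$. Properties (i) and (ii) also hold for $\psi$, and $\psi$ gives each central edge the same sides as $\phi$ does.

\medskip\noindent{\em Step 2: Cutting $\mathcal C$ into paths.} For a leaf $a$ of $\mathcal C$, the set $\psi^{-1}(a)$ is a side of a central edge, so it is not small. These sets are disjoint. Hence $\mathcal C$ has at most $n/R+|H|$ leaves, and at most as many nodes of degree three or more. Mark all these nodes, and also the nodes of $\psi(H)$. There are at most $\mu$ marks. They cut $\mathcal C$ into at most $\mu$ paths, whose interior nodes are unmarked and have degree two in $\mathcal C$.

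Discard the first $10W$ and the last $10W$ edges of each path. This discards at most $20W\mu$ edges. For a remaining edge $f$, its {\em window} is the set of nodes of $\mathcal C$ within distance $10W-1$ of an endpoint of $f$. The window consists of $20W$ interior nodes of the path containing $f$. Let $A_f$ be the set of vertices that $\psi$ maps into the window. By (ii), $A_f\subseteq U$. Each node lies in at most $20W$ windows, so $\sum_f|A_f|\le20Wn$. Discard also the edges with $|A_f|>kW$. There are at most $20n/k$ of them.

\medskip\noindent{\em Step 3: Every remaining edge is good.} Let $f$ be a central edge that was not discarded, and let $v$ be an endpoint of an edge of $\delta(f)$. By (i), $\psi(v)$ is within distance $1$ of an endpoint of $f$. By (i) again, all of $B(v,4W)$ is mapped to within distance $8W+1\le10W-1$ of an endpoint of $f$. So $B(v,4W)\subseteq A_f$, and $v$ is thin.

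Since $G$ is connected, $\delta(f)$ contains some edge $vw$. If all edges of $\delta(f)$ are inside $B(v,3W)$, then $f$ is good by (C3). Otherwise some edge $v'w'\in\delta(f)$ has $d(v,v')>3W$. Both $v$ and $v'$ are thin. Apply (C2) to the set of vertices of $B(v,W)$ that are on the same side as $v$. It shows that the edges of $\delta(f)$ inside $B(v,W)$ have weight at least $1$. The same holds for $B(v',W)$. These two balls are disjoint, so $f$ is good.
\end{proof}

\section{A Local Query Process and its Complexity}\label{sec:query}

In this section we choose $Q$ and $U$ so that Theorem~\ref{thm:structure} applies, $G[U]$ has bounded degree, and $G[U]$ can be explored quickly. Set
\[
\beta=\frac{\eta}{50},\qquad D=\Big\lceil\frac{4}{\beta^2}\Big\rceil,\qquad t=\frac{\beta}{4D},\qquad K=\Big\lceil\frac{2}{t\beta}\Big\rceil .
\]

As in \cite{BRRS24}, we give each vertex $v$ two {\em ports} $v^0$ and $v^1$. Let $\widehat G$ be the graph on the $2n$ ports in which $u^iv^j$ is an edge whenever $uv\in E$. Every pair of ports, adjacent or not, gets an independent uniform rank in $[0,1]$. Let $\widehat G_s$ consist of the edges of $\widehat G$ of rank below $s$, and let $M_s$ be its greedy matching.

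Let $Q$ be the 2-matching obtained by projecting $M_t$ to $G$. Thus $Z$ is the set of vertices with both ports matched in $M_t$. Let $\nu(v)$ be the number of neighbors of $v$ outside $Z$, and define
\[
U=\{v\notin Z:\ \nu(v)\le K\}.
\]
The graph $G[U]$ has maximum degree at most $K$. The next lemma provides the hubs. They are used only in the analysis.

\begin{lemma}\label{lem:hubs}
With probability at least $9/10$, some set $H$ with $|H|\le\eta n$ anchors $Q$ and contains $V\setminus(U\cup Z)$.
\end{lemma}
\begin{proof}
Let $H$ be the union of the following four sets. This union clearly anchors $Q$ and contains $V\setminus(U\cup Z)$.

{\em (a) The set of Observation~\ref{obs:dom}.} It has at most $\beta n+1$ vertices.

{\em (b) The vertices of $V(Q)$ that have degree less than $D$ in $G$.} A vertex of degree less than $D$ has fewer than $4D$ edges of $\widehat G$ at its ports. So this set has expected size at most $4Dtn=\beta n$.

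{\em (c) One vertex from each cycle of $Q$.} Reveal the edges of $\widehat G$ in order of rank. At most $n$ of them join the matching. Suppose that one joins at rank $s<t$, and that its component in the projection is then a path. This path has exactly two free ports, one at each end. If they are adjacent in $\widehat G$, the edge between them has not been revealed yet, since it would have been taken. So its rank is below $t$ with conditional probability $(t-s)/(1-s)\le t$. Every cycle arises by closing such a path with this edge. The expected number of cycles is therefore at most $tn\le\beta n$.

{\em (d) The set $V\setminus(U\cup Z)$.} For an edge $e$ of $\widehat G$, let $\mathcal A_e$ be the event that the greedy matching of $\widehat G_t-e$ leaves both endpoints of $e$ free. This event is independent of $\pi(e)$. If it occurs and $\pi(e)<t$, then $e\in M_t$. Hence
\[
t\sum_e\Pr[\mathcal A_e]\le\E|M_t|\le n.
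\]
Each edge of $G-Z$ has a copy $e$ in $\widehat G$ with both endpoints free in $M_t$, and then $\mathcal A_e$ occurs. So $G-Z$ has at most $n/t$ edges in expectation. The expected number of its vertices of degree more than $K$ is at most $2n/(tK)\le\beta n$.

In total $\E|H|\le4\beta n+1\le\eta n/10$, and Markov's inequality completes the proof.
\end{proof}

\paragraph{The query process:} To decide whether a port $a$ is matched in $M_s$, we run $\Scan(a,s)$ on $\widehat G$. We have no adjacency lists. So a scan at a port $b$ goes through all {\em pairs} $bb'$ in order of rank, and {\em examines} each with one distance query to see if it is an edge. Within a top-level call we store, for each port, the last pair examined and the edges found so far. Thus each ordered pair is examined at most once, and later scans skip the known non-edges.

Let $c_s(a)$ be the number of calls plus the number of pairs examined during the top-level call $\Scan(a,s)$. By standard techniques, recalled in Appendix~\ref{app}, the ranks can be generated on demand so that w.h.p.\ each top-level call takes $\Ot(c_s(a))$ time. All top-level calls use the same ranks.

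\begin{algorithm}[H]
\caption{$\Explore(v)$.}\label{alg:explore}
\lIf{$\Scan(v^0,t)=\Scan(v^1,t)=\true$}{\Return ``$v\in Z$''}
Query $d(v,w)$ for all $w\in V$ to find the neighbors of $v$.

For each neighbor $w$, run $\Scan(w^0,t)$ and $\Scan(w^1,t)$ to decide whether $w\in Z$.

\Return the neighbors of $v$, each labeled by whether it is in $Z$.
\end{algorithm}

Let $C(v)$ be $n$ plus the sum of $c_t(\cdot)$ over the top-level calls made by $\Explore(v)$. Put $\lambda=3\ln n$.

\begin{theorem}\label{thm:query}
There is an event $\mathcal E$ of probability $1-o(1)$ on which $\nu(v)\le\lambda/t$ for all $v\notin Z$, and such that
\[
\E\Big[\mathbf 1_{\mathcal E}\sum_{v\in V}C(v)\Big]=\Ot(n^2).
\]
\end{theorem}

We need two ingredients. The first says that early matches are cheap to verify. The second is the well-known fact that a prefix of the greedy order reduces degrees \cite{BFS12}.

\begin{lemma}\label{lem:prefix}
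For every $s\in(0,1]$, $\ \sum_a\E[c_s(a)]=O(n+sn^2\log n)$, where the sum is over all ports.
\end{lemma}
\begin{proof}
Condition on the edge set of $\widehat G_s$. Its edges are then in uniformly random order, and $\Scan(a,s)$ is the call $\Scan(a,\infty)$ on $\widehat G_s$. By Proposition~\ref{prop:beh}, the expected total number of recursive calls is $O(\log n)$ per edge of $\widehat G_s$. This graph has $O(sn^2)$ edges in expectation. Each examined edge leads to a recursive call, so it remains to count examined non-edges.

Fix an ordered pair $(b,b')$ that is not an edge of $\widehat G$. It can be examined only if its rank is below $s$, which has probability $s$. Condition on this and on the edge set of $\widehat G_s$. Let $\Gamma$ be $\widehat G_s$ together with an edge $e$ from $b$ to a new vertex, and give $e$ the rank of $bb'$. The edges of $\Gamma$ are in uniformly random order. For any port $a$, our run of $\Scan(a,s)$ agrees with the run of $\Scan(a,\infty)$ on $\Gamma$ until the moment when ours examines $(b,b')$. At that moment the run on $\Gamma$ makes a call along $e$. By Proposition~\ref{prop:beh} applied to $\Gamma$, the expected number of ports $a$ whose run examines $(b,b')$ is $O(\log n)$. Summing over the $O(n^2)$ ordered pairs proves the lemma.
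\end{proof}

\begin{claim}\label{clm:sparse}
Fix a port $a$ and $s\in(0,1]$. The probability that $a$ is free in $M_s$ and has more than $\lambda/s$ neighbors that are free in $M_s$ is at most $n^{-3}$.
\end{claim}
\begin{proof}
Let $N$ be the set of $\widehat G$-neighbors of $a$ that are free in the greedy matching of $\widehat G_s-a$. It is independent of the ranks of the edges at $a$. If $a$ is free in $M_s$, then the two matchings coincide. In that case $N$ is the set of free neighbors of $a$, and no edge from $a$ to $N$ has rank below $s$. Given $N$ with $|N|>\lambda/s$, the latter has probability $(1-s)^{|N|}\le e^{-\lambda}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:query}]
Let $I=\lceil\log_2n\rceil$ and $s_i=t2^{-i}$ for $0\le i\le I$. Let $\mathcal E$ be the event that the bad event of Claim~\ref{clm:sparse} occurs for no port and no $s_i$. By a union bound, $\Pr[\mathcal E]=1-o(1)$. Assume $\mathcal E$. Every vertex outside $Z$ has a port that is free in $M_t$, and hence in every $M_{s_i}$. Therefore
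\begin{equation}\label{eq:nu}
\text{if a port of $w$ is free in $M_{s_i}$, then }\nu(w)\le\lambda/s_i .
\end{equation}
Taking $i=0$ gives the first claim.

The ports of $w$ are scanned by $\Explore(w)$, and by $\Explore(v)$ for the $\nu(w)$ neighbors $v\notin Z$ of $w$. So
\[
\sum_vC(v)\le n^2+\sum_{w}\big(1+\nu(w)\big)\big(c_t(w^0)+c_t(w^1)\big).
\]
Fix a port $a$ of $w$. Let $i$ be the largest index such that $a$ is matched in $M_{s_i}$, or $i=0$ if there is none. A scan stops as soon as it finds the matching edge, so $c_t(a)=c_{s_i}(a)$. We also have $\nu(w)\le2\lambda/s_i$. Indeed, if $i<I$, then $a$ is free in $M_{s_{i+1}}$ and \eqref{eq:nu} applies. If $i=I$, then $\nu(w)\le n\le1/s_I$. It follows that on $\mathcal E$,
\[
\sum_vC(v)\le n^2+\sum_{i=0}^{I}\frac{3\lambda}{s_i}\sum_ac_{s_i}(a).
\]
By Lemma~\ref{lem:prefix} and $1/s_i\le2n/t$, the right-hand side has expectation $\Ot(n^2)$.
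\end{proof}

\section{Our Estimator for Graphic TSP}\label{sec:estimator}

It remains to estimate $\LP(U)$. We first show how to write down its constraints near a given vertex, and then how to solve it locally.

\paragraph{Finding the cuts in a ball:} The constraints (C3) depend on how the graph is connected far away from $v$. Apart from them, the algorithm only needs to know which distances equal one. The next lemma extends the bridge test of \cite{BRRS24}.

\begin{lemma}\label{lem:components}
Let $Y\subseteq V$ be nonempty, and let $\partial Y$ be the set of vertices outside $Y$ that have a neighbor in $Y$. Given $Y$ and $\partial Y$, the components of $G-Y$ can be found in $O(n|Y\cup\partial Y|)$ time.
\end{lemma}
\begin{proof}
Query all distances from $Y\cup\partial Y$. {\em Link} a vertex $w\notin Y$ to $b\in\partial Y$ if $d(w,b)\le d(w,Y)$. We claim that the links have the same components as $G-Y$.

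A $w$--$b$ path through $Y$ has length at least $d(w,Y)+1$. So if $w$ is linked to $b$, a shortest path between them avoids $Y$. Conversely, let $ww'$ be an edge of $G-Y$ with $d(w',Y)\le d(w,Y)$. Let $b$ be the last vertex outside $Y$ on a shortest path from $w'$ to $Y$. Then $d(w',b)=d(w',Y)-1$, and $d(w,b)\le d(w',Y)\le d(w,Y)$. So both $w$ and $w'$ are linked to $b$.
\end{proof}

Let $v$ be thin and $Y=B(v,3W)$, so that $|Y\cup\partial Y|\le kW$. All edges of $\delta(S)$ are inside $Y$ exactly when $S$ is a union of components of the graph obtained from $G$ by deleting the edges inside $Y$. Each of these components meets $Y$. They are determined by the components of $G-Y$ and the edges between $Y$ and $\partial Y$. So $v$ has at most $2^{kW}$ constraints (C3), and we can list their edge sets in $O(n)$ time.

\paragraph{Solving the program locally:} An edge with no endpoint in $U$ appears in no constraint. For $v\in U$, all edges from $v$ to $V\setminus U$ appear in exactly the same constraints. So without changing $\LP(U)$ we may keep one variable for each edge of $G[U]$, and one variable for each $v\in U$ that has a neighbor outside $U$.

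We assign each variable and each constraint to a vertex of $U$. An edge of $G[U]$ is assigned to its smaller endpoint, and the extra variable of $v$ is assigned to $v$. A constraint (C1) is assigned to the smallest vertex of $S$, and a constraint (C2) or (C3) to its thin vertex. Put $r_0=R+4W$. If a variable appears in a constraint, the two are assigned to vertices within distance $r_0$ in $G[U]$. Since $G[U]$ has maximum degree at most $K$, there is an integer $\Delta=\Delta(\epsilon)$ with the following properties. Each vertex is assigned at most $\Delta$ variables and at most $\Delta$ constraints, and each variable appears in at most $\Delta$ constraints.

\begin{lemma}\label{lem:shares}
There are a constant $r_1=r_1(\epsilon)$ and numbers $f_v\in[0,4\Delta]$, with $f_v=0$ for $v\notin U$, such that
\[
\LP(U)\le\sum_{v\in V}f_v\le\LP(U)+\epsilon n .
\]
For $v\in U$, the number $f_v$ can be computed in constant time from the variables and constraints assigned to the vertices within distance $r_1$ of $v$ in $G[U]$.
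\end{lemma}
\begin{proof}
Let $N\le\Delta n$ be the number of variables. Each constraint has the form $x(A)\ge b_A$, where $A$ is a nonempty set of variables and $b_A\in\{1,2\}$. On the box $[0,2]^N$ define the convex function
\[
f(x)=\sum_ex_e+\sum_A\max\{0,\,b_A-x(A)\}.
\]
Some optimal solution $x^*$ lies in the box, and $f(x^*)=\LP(U)$. Any $x$ can be made feasible by raising, for each violated constraint, one of its variables by the amount of the violation. So $f(x)\ge\LP(U)$ for all $x$ in the box.

We run $m=(2\Delta^2/\epsilon)^2$ steps of projected subgradient descent with step size $\gamma=2/(\Delta\sqrt m)$. Start from $x^0=0$. Let $g^i_e$ be $1$ minus the number of constraints that contain $e$ and are violated by $x^i$. Let $x^{i+1}$ be $x^i-\gamma g^i$ with each coordinate clipped to $[0,2]$. Since $g^i$ is a subgradient and $\|g^i\|^2\le\Delta^2N$,
\[
\|x^{i+1}-x^*\|^2\le\|x^i-x^*\|^2-2\gamma\big(f(x^i)-f(x^*)\big)+\gamma^2\Delta^2N .
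\]
Sum this over $0\le i<m$ and use convexity. The average $\bar x$ of $x^0,\dots,x^{m-1}$ satisfies
\[
f(\bar x)-f(x^*)\le\frac{4N}{2\gamma m}+\frac{\gamma\Delta^2N}{2}=\frac{2\Delta N}{\sqrt m}\le\epsilon n .
\]
Let $f_v$ be the sum of the terms of $f(\bar x)$ that are assigned to $v$. There are at most $2\Delta$ such terms, each in $[0,2]$. One step of the descent moves information by distance at most $2r_0$ in $G[U]$, so we can take $r_1=2r_0(m+1)$.
\end{proof}

\begin{lemma}\label{lem:time}
Given $v$, we can compute $f_v$ in time $\mathrm{time}(v)$, where on the event $\mathcal E$ and the success event of Appendix~\ref{app},
\[
\sum_v\mathrm{time}(v)=\Ot\Big(\sum_wC(w)\Big).
\]
\end{lemma}
\begin{proof}
The call $\Explore(w)$ tells us whether $w\in U$. If $v\notin U$, we return $0$. Otherwise we run a breadth-first search in $G[U]$ from $v$ to depth $r_2=r_1+r_0$. At each visited vertex we call $\Explore$ on its at most $K$ neighbors outside $Z$. This reveals its neighbors in $U$, and whether it has a neighbor outside $U$.

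This information determines the variables and the constraints (C1) assigned within distance $r_1$ of $v$. It also determines which of these vertices $u$ are thin. Indeed, $B(u,4W)\subseteq U$ if and only if no vertex within distance $4W-1$ of $u$ in $G[U]$ has a neighbor outside $U$, and in that case the ball is the same in $G$ and in $G[U]$. We thus get the constraints (C2). The constraints (C3) take $O(n)$ time for each of constantly many thin vertices.

We call $\Explore(w)$ on behalf of $v\ne w$ only if $w\notin Z$ and $w$ is adjacent to a vertex of $U$ within distance $r_2$ of $v$ in $G[U]$. On $\mathcal E$, such a $w$ has at most $\lambda/t$ neighbors in $U$. Each of them is within distance $r_2$ of at most $(K+1)^{r_2}$ vertices $v$. So each $w$ is explored $O(\log n)$ times over all choices of $v$. The time spent on (C3) is absorbed because $C(w)\ge n$.
\end{proof}

\begin{algorithm}[H]
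\caption{Final algorithm for graphic TSP.}\label{alg:final}
Fix the ranks implicitly. They determine $Z$, $U$, and the numbers $f_v$.

Sample $q=1600\Delta^2/\epsilon^2$ vertices $v_1,\dots,v_q$ independently and uniformly from $V$.

Compute $f_{v_1},\dots,f_{v_q}$ by Lemma~\ref{lem:time}, and let $\widetilde L=\frac nq\sum_if_{v_i}$.

\Return $\widetilde\tau=n+\frac12\widetilde L+4\epsilon n$.
\end{algorithm}

\begin{theorem}\label{thm:main}
For any fixed $\epsilon>0$, there is a randomized algorithm that, given distance queries to a connected $n$-vertex graph $G$, runs in $\Ot(n)$ time and w.h.p.\ returns $\widetilde\tau$ with
\[
\tau(G)\le\widetilde\tau\le n+\tfrac12\tau(G)+\epsilon n\le\big(\tfrac32+\epsilon\big)\tau(G).
\]
\end{theorem}
\begin{proof}
If $n$ is bounded in terms of $\epsilon$, we solve the instance exactly. Otherwise consider one run of Algorithm~\ref{alg:final}. Given the ranks, $\widetilde L$ has mean $\sum_vf_v$ and variance at most $16\Delta^2n^2/q$. By Chebyshev's inequality and Lemma~\ref{lem:shares}, with probability at least $99/100$,
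\[
\LP(U)-\epsilon n\le\widetilde L\le\LP(U)+2\epsilon n .
\]
Suppose that this holds and that the set $H$ of Lemma~\ref{lem:hubs} exists. The two parts of Theorem~\ref{thm:structure} give
\[
\tau(G)\le n+\tfrac12\LP(U)+3\epsilon n\le\widetilde\tau\le n+\tfrac12\LP(U)+5\epsilon n\le n+\tfrac12\tau(G)+6\epsilon n .
\]

The samples are independent of the ranks. By Theorem~\ref{thm:query} and Lemma~\ref{lem:time}, after excluding an event of probability $o(1)$, the expected running time is $\frac qn\cdot\Ot(n^2)=\Ot(n)$. We stop the run, and return $2n$, if it exceeds ten times this bound. A run then succeeds with probability at least $1-\frac1{10}-\frac1{100}-\frac1{10}-o(1)\ge\frac34$.

The median of $O(\log n)$ independent runs lies in the required interval w.h.p. Finally, we run the algorithm with a parameter at most $\epsilon/6$ in place of $\epsilon$, and use $\tau(G)\ge n$.
\end{proof}

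\section{A Single-Pass Streaming Algorithm}\label{sec:stream}

When the edges arrive in a stream, we can store the sparse part of the graph and run Algorithm~\ref{alg:meta} on it directly. No linear program is needed.

\begin{algorithm}[H]
\caption{Streaming algorithm for graphic TSP.}\label{alg:stream}
Let $D=\lceil400/\epsilon^2\rceil$. Start with empty edge sets $E_1,E_2,E_3,Q$.

\For{each arriving edge $uv$}{
\eIf{$u$ or $v$ has degree less than $D$ in $E_1$}{add $uv$ to $E_1$.}{
Call $uv$ {\em late}. Add it to $E_2$ if it creates no cycle there.

If $u$ and $v$ both have degree at most one in $Q$, add $uv$ to $Q$ if it creates no cycle there, and to $E_3$ otherwise.}}

Let $H$ be given by Observation~\ref{obs:dom} for the graph $(V,E_1)$.

\Return the tour of Algorithm~\ref{alg:meta} for $Q$ and $H$ in the graph $G_0=(V,E_1\cup E_2\cup E_3\cup Q)$.
\end{algorithm}

\begin{theorem}\label{thm:stream}
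For any $\epsilon\in(0,1)$, there is a deterministic single-pass algorithm that stores $O(n/\epsilon^2)$ edges of a connected graph $G$, runs in polynomial time, and outputs a tour of size at most $n+\frac12\tau(G)+\epsilon n$.
\end{theorem}
\begin{proof}
If $n<10/\epsilon$, we store the graph and run Christofides' algorithm. Otherwise we run Algorithm~\ref{alg:stream}, and find $H$ by the method of conditional expectations. We have $|E_1|\le Dn$, and $E_2$ and $Q$ are forests. Each edge of $E_3$ joins the ends of a path that was once a component of $Q$. Fewer than $n$ such paths ever arise, so $|E_3|<n$. This proves the space bound.

The graph $G_0$ is connected, because $E_2$ is a spanning forest of the late edges. Both endpoints of a late edge have degree at least $D$ in $E_1$, so the map $h$ of Algorithm~\ref{alg:meta} is defined on them. In particular $H$ anchors $Q$ in $G_0$. Every edge that is not stored is late and has an endpoint in $Z$.

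Consider the graph on $H$ that joins $h(u)$ and $h(v)$ for each $uv\in E_2$, and take a spanning forest of it. Each edge of this forest corresponds to a walk of at most three edges in $G_0$. Let $P$ be the set of edges on these walks. Then $|P|\le3|H|$, and $P$ connects $h(u)$ to $h(v)$ whenever $u$ and $v$ are connected by late edges.

Take an optimal tour of $G$. Replace each of its unstored edges $yz$, where $z\in Z$, by the edge $y\,h(y)$, or by nothing if $y\in H$. This gives a multiset $\Omega'$ of at most $\tau(G)$ edges of $G_0$.

Consider a cut of $G_0^*$ that contains no edge of $P$, and an unstored edge $yz$ as above. The node of $z$ contains the hub $h(z)$ or the hub $h(s(z))$, and $P$ connects both of them to $h(y)$. So $z$ and $h(y)$ are on the same side of the cut. Thus $\Omega'$ crosses this cut as often as the optimal tour does, which is at least twice.

It follows that the vector $\frac12\chi^{\Omega'}+\chi^P$ has weight at least $1$ on every cut of $G_0^*$, where $\chi$ denotes the multiplicity vector. Summing over the $2|J|$ cuts of Proposition~\ref{prop:packing} gives $|J|\le\frac12\tau(G)+3|H|$. By Lemma~\ref{lem:swap}, the tour has size at most $n+\frac12\tau(G)+5|H|$. Finally, $5|H|\le\epsilon n/2+5\le\epsilon n$.
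\end{proof}

\section{Barriers to Further Improvement}\label{sec:lb}

The arguments in this section are those of \cite{BRRS24}. We restate them in a form that covers both of our models.

\subsection{Conditional Hardness for the Approximation Ratio}

\begin{proposition}[Following \cite{BRRS24}]\label{prop:barrier}
Fix $\delta\in(0,1/2)$, and consider bipartite graphs with $m$ vertices on each side.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item Suppose graphic TSP can be estimated within $3/2-\delta$ in $n^{1+o(1)}$ time. Then $m^{1+o(1)}$ time and adjacency matrix queries suffice to distinguish graphs with a perfect matching from graphs with no matching larger than $(1+\delta)m/2$.
\item Suppose a $(3/2-\delta)$-approximate tour can be found in one pass and $\Ot(n)$ space. Then a matching larger than $(1+\delta)m/2$ can be found in one pass and $\Ot(m)$ space in every graph that has a perfect matching.
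\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Gamma$ have sides $X$ and $Y$, and let $r=\lceil2/\delta\rceil$. Take copies $X_1,\dots,X_r$ of $X$ and $Y_1,\dots,Y_r$ of $Y$, which have $N=2rm$ vertices in all. Put a copy of $\Gamma$ between $X_i$ and $Y_i$ for $i\le r$, and between $X_i$ and $Y_{i+1}$ for $i<r$. Add an apex adjacent to all vertices, and call the result $G$. A distance query to $G$ needs at most one query to $\Gamma$, and each edge of $\Gamma$ yields fewer than $2r$ edges of $G$.

If $\Gamma$ has a perfect matching, its copies form $m$ disjoint paths that cover the $N$ vertices. Joining their ends to the apex gives $\tau(G)\le N+m$. Hence $(3/2-\delta)\tau(G)<(3-\delta)N/2$.

Conversely, take any tour of size less than $(3-\delta)N/2$. Traverse it, and list the $N$ non-apex vertices cyclically in order of first visit. More than $(1+\delta)N/2$ consecutive pairs are then joined by a single edge of the tour. These edges project to a bipartite multigraph on $X\cup Y$ of maximum degree at most $2r$. By K\"onig's edge-coloring theorem, it contains a matching larger than $(1+\delta)m/2$. Both claims follow.
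\end{proof}

The problem in (a) is the one posed in \cite{BRRS24}. The algorithm of \cite{BRRS23} beats the greedy ratio $1/2$ in time $m^{1+\gamma}$, but its advantage vanishes as $\gamma\to0$. Regarding (b), Assadi, Jiang, and Xiang \cite{AJX26} proved that no single-pass semi-streaming algorithm beats the ratio $1/2$ for maximum matching. Part (b) needs hard instances with a perfect matching, so we do not claim an unconditional lower bound for tours.

\subsection{An Information-Theoretic Lower Bound on the Running Time}

A star has cost $2n-2$. Adding a random Hamiltonian path on its leaves lowers the cost to $n$. The two metrics agree on all pairs except the edges of the path, and $\Omega(n)$ queries are needed to hit one of them with constant probability. So every constant ratio below $2$ needs $\Omega(n)$ queries, and the running time of Theorem~\ref{thm:main} is optimal up to polylogarithmic factors.

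\appendix
\section{Implementation Details}\label{app}

Section~\ref{sec:query} needs to list the $r$ lowest-ranked pairs at a port in $\Ot(r)$ time, without generating all $\Theta(n^2)$ ranks. We use the method of \cite{ORRR12} and \cite[Appendix A]{Beh21}, applied to the complete graph on the $N=2n$ ports. It makes no distance queries. As usual, ranks are stored with $O(\log n)$ bits, which keeps them distinct w.h.p.

Split $[0,1]$ into the intervals $I_0=[0,1/N]$ and $I_j=(2^{j-1}/N,2^j/N]\cap[0,1]$ for $j\ge1$. Each port {\em opens} these intervals in increasing order, as needed. We maintain that once a port has opened $I_j$, all of its pairs with rank in $I_j$ are known and are stored in a search tree at that port.

Suppose that $a$ opens $I_j$. A pair $ab$ is {\em undecided} if it has no rank yet and $b$ has not opened $I_j$. All that is known about such a pair is that its rank is not in an earlier interval. So the undecided pairs fall in $I_j$ independently, with a common probability $p_j=O(2^j/N)$. We select each of the $N-1$ pairs at $a$ with probability $p_j$, using geometric jumps to skip the others. Each selected pair that is undecided gets a uniform rank in $I_j$, and is stored at both of its ports. By a Chernoff bound this takes $\Ot(2^j)$ time w.h.p.

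Again by a Chernoff bound, w.h.p.\ every port has $\Omega(2^j)$ pairs of rank at most $2^j/N$, for all $j$ such that $2^j$ is at least a large constant times $\log n$. So listing the $r$ lowest pairs at a port opens only intervals with $2^j=O(r+\log n)$, and takes $\Ot(r)$ time. Each call of $\Scan$ looks at most one pair beyond those already examined at its port. Hence, on these events, every top-level call $\Scan(a,s)$ takes $\Ot(c_s(a))$ time.

\end{document}
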